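\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bdry}{\partial_\infty}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Random groups and fixed point exponents]{Random groups, fixed point exponents and conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the supremum $\wp(\Gamma)$ of the exponents $p$ for which a random group $\Gamma$ has the fixed point property on $L^p$--spaces, and the conformal dimension of its boundary. In the binomial triangular model with $m$ generators and relator probability $D/m^2$, both equal $\log_2D+O(1)$ when $\log m\le D\le m^{c/\log\log m}$. In the triangular density model, both are comparable to $(3d-1)\log m/(1-2d)$, with absolute constants, for all $1/3<d<1/2$.

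In the Gromov density model we prove the fixed point property for $p$ up to $c(4d-1)\,l\log(2k-1)/(1-2d)$, for all $1/4<d<1/2$ and with no restriction on the length $l$. Together with known bounds, this determines the conformal dimension up to an absolute factor at every density below $1/2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A group has \emph{property $FL^p$} if each of its affine isometric actions on an $L^p$--space fixes a point. For finitely generated groups, $FL^2$ is Kazhdan's property (T). The larger $p$ is, the more rigidity the property expresses, and so it is natural to measure a Kazhdan group $\Gamma$ by the number
\[
\wp(\Gamma)=\sup\{p:\Gamma\text{ has }FL^p\}.
\]
For a non-elementary hyperbolic group this number is finite. Indeed, Bourdon \cite{Bou16} proved that
\begin{equation}\label{eq:bourdon}
\wp(\Gamma)\le\Confdim(\bdry\Gamma),
\end{equation}
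where the right hand side is the Ahlfors regular conformal dimension of the boundary. Whether equality holds for hyperbolic Kazhdan groups is asked in \cite{Bou12} and \cite[Question 1.4]{DM}. In this paper we estimate both sides of \eqref{eq:bourdon} for random groups.

Our fixed point theorems also apply to distorted copies of $L^p$.

\begin{definition}
Let $p\ge2$ and $\Lambda\ge1$. A real Banach space is a \emph{$(p,\Lambda)$--space} if, for every $\eps>0$, each of its finite dimensional subspaces is at Banach--Mazur distance at most $\Lambda+\eps$ from a subspace of an $L^p$--space. A group has \emph{property $F(p,\Lambda)$} if all its affine isometric actions on $(p,\Lambda)$--spaces have fixed points.
\end{definition}

This property passes to quotients and implies $FL^p$. It also gives fixed points for affine actions on $L^p$--spaces whose linear part $\pi$ is bounded by $\Lambda$, since these are isometric for the norm $\sup_g\|\pi(g)x\|$.

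\subsection{Random groups and fixed point properties}

A group in the \emph{binomial triangular model} $\Gamma(m,\rho)$ has $m$ generators, and each cyclically reduced word of length three is a relator independently with probability $\rho$. Throughout we write
\[
D=\rho m^2,
\]
so that a generator occurs in about $24D$ relators. In the \emph{triangular density model} $\cM(m,d)$ one takes instead a uniformly random set of $\lfloor(2m-1)^{3d}\rfloor$ such words, which corresponds to $D\asymp m^{3d-1}$. A property holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $m\to\infty$. These groups are a.a.s.\ infinite and hyperbolic for $d<1/2$, and have property (T) for $d>1/3$ \cite{Zuk,KK}. The threshold for (T) is at $D\asymp\log m$ \cite{ALS}.

Above this threshold, Dru\c{t}u and Mackay \cite{DM} proved $FL^p$ for $p$ up to a multiple of $(\log D/\log\log D)^{1/2}$. De Laat and de la Salle \cite{dLdlS} removed the double logarithm, and Oppenheim \cite{Opp20} reached $p\le\frac12\log D-C$. We prove the following two results. In all the theorems of this introduction, $c$ and $C$ are positive \emph{absolute} constants.

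\begin{theorem}\label{thm:binomial}
If $\log m\le D\le m^{1/2}$, then a.a.s.\ a group in $\Gamma(m,\rho)$ has $F(p,\Lambda)$ for all $p\ge2$ and $\Lambda\ge1$ with $(2\Lambda)^p\le D/C$.
\end{theorem}

The distortion allowed in \cite[Theorem 1.6]{DM} satisfies $\Lambda^p\le2$, so the conclusion of that theorem holds for all $2\le p\le\log_2D-C$. As $d$ approaches $1/2$, the range becomes much larger.

\begin{theorem}\label{thm:density}
Fix $d\in(\frac13,\frac12)$ and $\Lambda\ge1$. Then a.a.s.\ a group in $\cM(m,d)$ has $F(p,\Lambda)$ for all
\[
2\le p\le c\,\frac{3d-1}{1-2d}\cdot\frac{\log m}{\log2\Lambda}.
\]
\end{theorem}

In the \emph{Gromov density model} $\cD(k,l,d)$ there are $k\ge2$ generators and a uniformly random set of $\lfloor(2k-1)^{dl}\rfloor$ cyclically reduced relators of length $l$, and ``a.a.s.'' refers to $l\to\infty$. For $d>1/3$, property $FL^p$ was proved in \cite{DM} when $k\ge10\cdot2^p$. Oppenheim \cite{Opp21} then proved it for $p$ up to a multiple of $(3d-1)l\log(2k-1)$, when $3$ divides $l$. Recently he showed \cite{Opp26} that for every $d>1/4$ it holds for $p\le C_{k,d}(l/\log l)^{1/2}$. Below density $1/4$ even property (T) fails, by a theorem of Ashcroft \cite{Ash}. We obtain a range linear in $l$ at every density above $1/4$.

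\begin{theorem}\label{thm:gromov}
Fix $k\ge2$, $d\in(\frac14,\frac12)$ and $\Lambda\ge1$. Then a.a.s., as $l\to\infty$ through all integers, a group in $\cD(k,l,d)$ has $F(p,\Lambda)$ for all
\[
2\le p\le c\,\frac{4d-1}{1-2d}\cdot\frac{l\log(2k-1)}{\log2\Lambda}.
\]
\end{theorem}

\subsection{Conformal dimension}

In $\cM(m,d)$, the upper bound that was known is $\Confdim(\bdry\Gamma)\le30\log(2m-1)/(1-2d)$ \cite[Proposition 10.6]{DM}. Its ratio to the lower bound of \cite{Opp20} blows up at both ends of the interval $(\frac13,\frac12)$. We close both gaps. Near the threshold we determine the two invariants up to a bounded additive error; in particular, Theorem~\ref{thm:binomial} is optimal there for $\Lambda=1$, up to the value of $C$.

\begin{theorem}\label{thm:additive}
If $\log m\le D\le m^c$, then a.a.s.\ $\Gamma\in\Gamma(m,\rho)$ satisfies
\[
\log_2D-C\le\wp(\Gamma)\le\Confdim(\bdry\Gamma)\le\big(1+m^{-c/\log D}\big)\log_2D+C.
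\]
Thus for $\log m\le D\le m^{c/\log\log m}$, both $\wp(\Gamma)$ and $\Confdim(\bdry\Gamma)$ are equal to $\log_2D+O(1)$.
\end{theorem}

\begin{theorem}\label{thm:confdim}
Fix $d\in(\frac13,\frac12)$ and $\eps>0$. Then a.a.s.\ $\Gamma\in\cM(m,d)$ satisfies
\[
\max\Big\{\frac{1-\eps}{\log2},\frac{c}{1-2d}\Big\}\le\frac{\wp(\Gamma)}{(3d-1)\log m}\le\frac{\Confdim(\bdry\Gamma)}{(3d-1)\log m}\le\frac{1+\eps}{\log\frac{1-d}{d}}.
\]
When $3d-1\le c$, the last term can be replaced by $(1+e^{-c/(3d-1)})/\log2$.
\end{theorem}

Since $\log\frac{1-d}{d}\ge2(1-2d)$, the two sides of \eqref{eq:bourdon} differ by at most an absolute factor at all these densities, and their ratio tends to $1$ as $d\to1/3$.

For the Gromov model, the bounds of Mackay \cite{Mac12,Mac16}, Frost \cite{Fro} and Oppenheim \cite{Opp21} are collected in \cite[Corollary 1.3]{Fro}: for $0<d<1/2$, a.a.s.
\[
\frac{dl}{C|\log d|}\le\frac{\Confdim(\bdry\Gamma)}{\log(2k-1)}\le\frac{Cdl}{(1-2d)|\log d|}.
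\]
These match for $d\le1/3$. For $d\ge1/3$, Theorem~\ref{thm:gromov} and \eqref{eq:bourdon} show that the upper bound is the correct one.

\begin{corollary}
For all $k\ge2$ and $d\in(0,\frac12)$, a.a.s.\ $\Gamma\in\cD(k,l,d)$ satisfies
\[
\frac1C\le\Confdim(\bdry\Gamma)\cdot\frac{(1-2d)|\log d|}{d\,l\log(2k-1)}\le C.
\]
\end{corollary}

Three questions are not settled here. For a fixed density we do not determine the limit of $\wp(\Gamma)/\log m$, or prove that it exists. We do not decide whether \eqref{eq:bourdon} is an exact equality for random groups. Finally, we have no upper bound showing that the factor $4d-1$ in Theorem~\ref{thm:gromov} is needed.

\subsection{Methods}

Our fixed point criterion is a variant of \.Zuk's \cite{Zuk}, and is closest to Oppenheim's condition that the Markov operator of the link have norm less than $1/2$ \cite{Opp20}. To get the sharp constant we avoid interpolation, which loses a factor of $2$, and use instead the substitution $f\mapsto|f|^{p/2}$, in the spirit of Matou\v{s}ek \cite{Mat}.

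Near density $1/2$ we apply the criterion to large triangles, with sides of length about $1/(1-2d)$, made from pieces of the flat triangular lattice. The model here is the role of flats in $\widetilde A_2$--buildings \cite{LdlSW}. We estimate the resulting operators by the trace method together with disjoint paths, as is done for graph matrices \cite{AMP,JPRTX} and random tensor networks \cite{Has}. The idea used near density $1/4$, that one only needs expansion between quarters of relators, is Oppenheim's \cite{Opp26}. The use of subwords as new generators comes from \cite{Zuk,KK}.

As in \cite{Mac12}, which relies on \cite{BF}, our upper bounds come from visual metrics with a large parameter. Two things are different. We measure distances by galleries of triangles, so that balls grow like powers of $D$ rather than of $m$. And we read off the parameter directly from the growth of balls in van Kampen diagrams.

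\subsection{Plan of the paper}

Section~\ref{sec:criterion} contains the fixed point criterion, and Section~\ref{sec:binomial} proves Theorem~\ref{thm:binomial}. Large triangles, and Theorem~\ref{thm:density}, are the subject of Section~\ref{sec:large}. In Section~\ref{sec:upper} we give a deterministic bound on conformal dimension, which is applied to random triangular groups in Section~\ref{sec:confdim}. Section~\ref{sec:gromov} treats the Gromov model.

\subsection{Notation}

Logarithms without a subscript are natural. Finite sets carry the uniform probability measure unless we say otherwise. A kernel $W(u,v)$ acts by $Wf(u)=\int W(u,v)f(v)\,dv$, and $\|W\|_{p\to p}$ is its norm between $L^p$--spaces.

The relator set of a density model can be coupled so that a.a.s.\ it contains a binomial set of half its size in expectation, and is contained in one of twice its size. So properties preserved by adding relators, and properties preserved by deleting them, transfer from the binomial models to the density models. We use this without further comment.

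\section{A fixed point criterion}\label{sec:criterion}

Let $T$ be a linear map between spaces of functions on two finite probability spaces, and let $E$ be a $(p,\Lambda)$--space. By Fubini's theorem, a bound $\|Tf\|_p\le\theta\|f\|_p$ for real functions gives
\begin{equation}\label{eq:vector}
\|Tf\|_p\le\Lambda\theta\|f\|_p
\end{equation}
for $E$--valued functions. The same is true when both bounds are restricted to functions of mean zero.

By a \emph{frame} for $\Gamma$ we mean a finite probability space $(\Omega,\nu)$ of full support, with a measure preserving involution $u\mapsto\bar u$, and a map $\Omega\to\Gamma$ which turns the involution into inversion and whose image generates a finite index subgroup $\Gamma_0$. We use the same letter for a point of $\Omega$ and its image. Given an affine isometric action of $\Gamma_0$ on $E$ with linear part $\pi$, put
\[
\cE(x)=\Big(\int\|u\cdot x-x\|^p\,d\nu(u)\Big)^{1/p},\qquad Mx=\int u\cdot x\,d\nu(u).
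\]
The first half of the next lemma is the usual rescaling argument; compare \cite[Proposition 3.1]{Bou12}.

\begin{lemma}\label{lem:rescale}
If $\Gamma$ does not have $F(p,\Lambda)$, then $\Gamma_0$ has an affine isometric action on a $(p,\Lambda)$--space with $\inf_x\cE(x)>0$ and $\inf_x\|Mx-x\|=0$.
\end{lemma}

\begin{proof}
Take an action of $\Gamma$ without fixed points. Then $\Gamma_0$ has none either, as otherwise we could average over a finite orbit. For each $j\ge1$ there is a point $x_j$ such that $\cE(y)\ge\cE(x_j)/2$ whenever $\|y-x_j\|\le j\cE(x_j)$. If not, by repeatedly halving $\cE$ we would build a sequence converging to a fixed point. Move $x_j$ to the origin, rescale by $1/\cE(x_j)$ and take an ultralimit. This gives an action of $\Gamma_0$ on an ultrapower $E$ of the original space, with $\cE\ge1/2$ everywhere. The space $E$ is again a $(p,\Lambda)$--space.

Let $\pi(\nu)=\int\pi(u)\,d\nu$. The vectors $Mx-x$ form the affine subspace $M0+(\pi(\nu)-1)E$. If this is at positive distance from $0$, there is $\phi\in E^*$ with $\phi\circ\pi(\nu)=\phi$ and $\phi(M0)\ne0$. As $E$ is superreflexive, $E^*$ has an equivalent strictly convex norm invariant under the dual representation \cite[Proposition 2.3]{BFGM}. Hence $\phi\circ\pi(u)=\phi$ for all $u\in\Omega$. Since $\bar u\cdot0=-\pi(\bar u)(u\cdot0)$, we get $\phi(\bar u\cdot0)=-\phi(u\cdot0)$. So $\phi(M0)=0$, a contradiction.
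\end{proof}

\begin{proposition}\label{prop:criterion}
Let $\Omega$ be a frame for $\Gamma$. Suppose that for each $u\in\Omega$ we are given a probability measure on the pairs $(v,z)\in\Omega^2$ with $uv=z$ in $\Gamma$. Let $Af(u)$ and $Bf(u)$ be the expectations of $f(v)$ and $f(z)$ for this measure. If
\[
\|Af\|_p\le\theta\|f\|_p\quad\text{and}\quad\|Bf\|_p\le\theta\|f\|_p
\]
for all real $f$ of mean zero, and $2\Lambda\theta<1$, then $\Gamma$ has $F(p,\Lambda)$.
\end{proposition}

\begin{proof}
Suppose not, and take the action given by Lemma~\ref{lem:rescale}. For $x\in E$, the function $f(v)=v\cdot x-Mx$ has mean zero, and $\|f\|_p\le\cE(x)+\|Mx-x\|$. Averaging the identity $uv\cdot x=z\cdot x$ gives
\[
u\cdot Mx-Mx=Bf(u)-\pi(u)Af(u).
\]
By \eqref{eq:vector}, $\cE(Mx)\le2\Lambda\theta\big(\cE(x)+\|Mx-x\|\big)$. The map $M$ is $1$--Lipschitz, so $\|M^{j+1}x-M^jx\|\le\|Mx-x\|$ for all $j$. Iterating, we find
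\[
\limsup_{j\to\infty}\cE(M^jx)\le\frac{2\Lambda\theta}{1-2\Lambda\theta}\|Mx-x\|.
\]
The right hand side can be made arbitrarily small, which contradicts $\inf\cE>0$.
\end{proof}

\section{Fixed point properties in the binomial triangular model}\label{sec:binomial}

\begin{lemma}\label{lem:markov}
Let $A$ be a Markov operator on a finite probability space, and suppose that $\|Ag-\int g\|_2\le\lambda\|g\|_2$ for all $g$. Then for $p\ge2$ and $f$ of mean zero,
\[
\|Af\|_p^p\le8\lambda^2\|f\|_p^p.
\]
\end{lemma}

\begin{proof}
Normalise so that $\|f\|_p=1$, and let $g=|f|^{p/2}$. Then $\int g\le\|g\|_2=1$, and $|Af|^{p/2}\le Ag$ by Jensen's inequality. On the set where $|Af|^{p/2}>2$ we have $|Af|^{p/2}\le2(Ag-\int g)$, so the integral of $|Af|^p$ over this set is at most $4\lambda^2$. Elsewhere $|Af|^p\le4|Af|^2$, and $\|Af\|_2^2\le\lambda^2\|f\|_2^2\le\lambda^2$.
\end{proof}

The \emph{link} of a triangular presentation $\langle S\mid R\rangle$ is the multigraph on $S\cup S^{-1}$ in which each relator $xyz$ contributes the edges $\{x^{-1},y\}$, $\{y^{-1},z\}$ and $\{z^{-1},x\}$. We need the following special case of a result of de Laat and de la Salle.

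\begin{theorem}[{\cite[Proposition 7.5]{dLdlS}}]\label{thm:link}
There is a constant $C_0$ such that, for $\log m\le D\le m^{1/2}$, a.a.s.\ the link of a group in $\Gamma(m,\rho)$ is connected, and the eigenvalues of its Markov operator other than $1$ have modulus at most $(C_0/D)^{1/2}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:binomial}]
Let $\Omega=S\cup S^{-1}$, with $\nu$ proportional to the degree in the link. The triangles of the Cayley complex on the edge from $1$ to $u$ correspond bijectively to the edges of the link at $u$, and also to those at $u^{-1}$. In particular $\nu$ is invariant under inversion. A uniformly random such triangle gives a relation $uv=z$, where $z$ is a random neighbour of $u$ in the link and $v$ is a random neighbour of $u^{-1}$. Thus $B$ is the Markov operator of the link and $Af(u)=Bf(u^{-1})$. By Lemma~\ref{lem:markov} and Theorem~\ref{thm:link} we may take $\theta=(8C_0/D)^{1/p}$ in Proposition~\ref{prop:criterion}. This gives $F(p,\Lambda)$ whenever $(2\Lambda)^p<D/(8C_0)$.
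\end{proof}

\section{Large triangles and densities close to \texorpdfstring{$1/2$}{1/2}}\label{sec:large}

The result of this section is stated so that it applies to the Gromov model as well.

\begin{proposition}\label{prop:large}
Fix $0<\eta\le1/400$ and $\Lambda\ge1$. Let $\Sigma_1,\Sigma_2,\Sigma_3$ be sets of size $n$, each with an involution. Let $R\subset\Sigma_1\times\Sigma_2\times\Sigma_3$ contain each triple independently with probability at least $n^{-3/2-\eta}$. Then the following holds a.a.s.\ as $n\to\infty$.

Let $\Gamma$ be a group with maps $\Sigma_i\to\Gamma$ turning the involutions into inversion. Suppose that $s_1s_2s_3=1$ for all $(s_1,s_2,s_3)\in R$, and that $\Sigma_1$ generates a subgroup of finite index. Then $\Gamma$ has $F(p,\Lambda)$ for all
\[
2\le p\le\frac{\log n}{6000\,\eta\log2\Lambda}.
\]
\end{proposition}

We fix the even integer $L=2\lfloor1/(400\eta)\rfloor$, so that
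\begin{equation}\label{eq:L}
1/400\le\eta L\le1/200.
\end{equation}

\subsection{A folded cylinder}

Tile the plane by unit equilateral triangles, with a vertex at the origin and with one family of edges horizontal. Take the band formed by the $4L$ rows above the horizontal axis and the $4L$ rows below it. Let $\Delta$ be the quotient of this band by the group generated by the half-turns about $(0,0)$ and $(3L/2,0)$. Equivalently, $\Delta$ is a cylinder with circumference $3L$ and $4L$ rows, whose bottom circle has been folded onto an arc. So $\Delta$ is a disc with $24L^2$ triangles.

Half-turns preserve orientation and the three edge directions. We number the directions so that $1$ is horizontal and every triangle has sides of directions $1,2,3$ in anticlockwise order. The boundary of $\Delta$ is the top line of the band, with the horizontal coordinate taken modulo $3L$. Divide it into the arcs
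\[
I_u=[L,2L],\qquad I_v=[2L,3L],\qquad I_w=[0,L].
\]

The triangles lying between two consecutive lattice lines of direction $i$ form a \emph{strip}, which crosses edges of the other two directions. In $\Delta$ the horizontal strips close up into $4L$ \emph{rings} of $6L$ triangles each. For each slanted direction there are $3L/2$ disjoint strips, each joining two boundary edges. Such a strip consists of two \emph{half-strips} running from the boundary to the fold, and each half-strip meets every ring.

A strip of slope $60^\circ$ that meets the axis in $[j,j+1]$ ends at the edges $[2L+j,2L+j+1]$ and $[2L-j-1,2L-j]$. These are mirror images in the point $2L$. Likewise the ends of a strip of slope $120^\circ$ are mirror images in $-2L\equiv L$. Therefore:
\begin{equation}\label{eq:strips}
\begin{gathered}
\text{at slope $60^\circ$, $L$ strips join $I_u$ to $I_v$, and $L/2$ join $I_w$ to itself;}\\
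\text{at slope $120^\circ$, $L$ strips join $I_u$ to $I_w$, and $L/2$ join $I_v$ to itself.}
\end{gathered}
\end{equation}

For a set $Y$ of triangles, let $\partial Y$ be the set of edges with a triangle of $Y$ on exactly one side. For a set $Q$ of boundary edges of $\Delta$, put
\[
\varphi_Q(Y)=\tfrac12|\partial Y|-|\partial Y\cap Q|-\eta|Y|.
\]
The triangles of $Y$ have $(3|Y|+|\partial Y|)/2$ edges in total. So $\varphi_Q(Y)$ is the number of these edges outside $Q$, minus $(\frac32+\eta)|Y|$.

\begin{lemma}\label{lem:safe}
Let $Y\ne\emptyset$. If $Y$ contains no ring, or if $|Q|\le L$, then $\varphi_Q(Y)\ge1/4$.
\end{lemma}

\begin{proof}
Let $e_i$ be the number of edges of $\partial Y$ crossed by strips of direction $i$, so that $2|\partial Y|=e_1+e_2+e_3$. Let $y\le3L$ be the number of boundary edges of $\Delta$ in $\partial Y$. By \eqref{eq:L}, $\eta|Y|\le0.12L$.

Suppose first that $Y$ contains no ring, and that it meets $h\ge1$ rings. Then $e_1\ge2h$ and $|Y|\le6Lh$. If $Y$ contains no half-strip, then each half-strip which starts at one of the $y$ boundary edges leaves $Y$ before the fold. So $e_2,e_3\ge2y$, and $\varphi_Q(Y)\ge h/2-6\eta Lh\ge1/4$. If $Y$ contains a half-strip, then $h=4L$ and $e_2,e_3\ge y$. So $\varphi_Q(Y)\ge2L-y/2-0.12L\ge1/4$.

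Now suppose that $Y$ contains a ring and $|Q|\le L$. Every slanted strip meets $Y$, and so crosses two edges of $\partial Y$. Thus $e_2,e_3\ge3L$, and $\varphi_Q(Y)\ge3L/2-L-0.12L\ge1/4$.
\end{proof}

\subsection{Counting labellings}

Let $q=n^{-3/2-\eta}/(24L^2)$. We may assume that $R$ contains independent random sets $R_t$, one for each triangle $t$ of $\Delta$, each containing every triple independently with probability $q$.

A \emph{labelling} gives each oriented edge of direction $i$ a label in $\Sigma_i$, so that reversing the edge applies the involution. Reading anticlockwise, each triangle then carries a triple in $\Sigma_1\times\Sigma_2\times\Sigma_3$. Define functions of the labelling by
\[
\xi_t=q^{-1}\mathbf 1_{\{\text{the triple of $t$ is in }R_t\}}-1,\qquad\xi_Y=\prod_{t\in Y}\xi_t,\qquad T=\prod_t(1+\xi_t)=\sum_Y\xi_Y.
\]
Let $u,v,w\in\Sigma_1^L$ be the words read from left to right on $I_u,I_v,I_w$. Then $T\ge0$, and where $T>0$ the disc is a van Kampen diagram, so that $uvw=1$ in $\Gamma$. We write $\av{\cdot}_Q$ for the average over the labels of the edges outside $Q$; it is a function of the labels on $Q$. The symbol $\bE$ is reserved for expectation over the sets $R_t$.

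Both estimates below come from moments of order $2j$, and the constants in their proofs may depend on $L$ and $j$. The \emph{rank} $r(P)$ of a partition $P$ of $\{1,\dots,2j\}$ is $2j$ minus its number of blocks. Given labellings $\omega_1,\dots,\omega_{2j}$ and $t\in Y$, let $P_t$ be the partition recording which of them give $t$ the same triple. We have $\bE\xi_t=0$ and $|\bE\xi_t^a|\le2q^{1-a}$. So $\bE\prod_i\xi_Y(\omega_i)$ vanishes if some $P_t$ has a singleton block. Otherwise
\begin{equation}\label{eq:moment}
r(P_t)\ge j\ \text{ for all }t\in Y,\qquad\Big|\bE\prod_i\xi_Y(\omega_i)\Big|\le Cn^{(3/2+\eta)\sum_tr(P_t)}.
\end{equation}
The number of possible families $(P_t)$ is bounded independently of $n$.

\begin{lemma}\label{lem:pointwise}
Let $Y\ne\emptyset$. If $Y$ contains no ring, or if $|Q|\le L$, then a.a.s.\ $\sup|\av{\xi_Y}_Q|\le n^{-1/10}$.
\end{lemma}

\begin{proof}
Fix the labels on $Q$. The $2j$-th power of $\av{\xi_Y}_Q$ is an average over $2j$ labellings which are independent outside $Q$. For these to produce a given family $(P_t)$, the labels of each edge $e\notin Q$ must be constant on the blocks of $P_t$ for every $t\in Y$ containing $e$. This has probability at most $n^{-\max_{t\ni e}r(P_t)}$, independently for different edges.

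Put $Y_s=\{t\in Y:r(P_t)\ge s\}$. By \eqref{eq:moment}, the family contributes at most $Cn^{-\sum_{s\ge1}\varphi_Q(Y_s)}$ to the expectation. By Lemma~\ref{lem:safe} every term of the sum is non-negative, and the first $j$ terms, for which $Y_s=Y$, are at least $1/4$. Hence $\bE\av{\xi_Y}_Q^{2j}\le Cn^{-j/4}$, and the bound fails with probability at most $Cn^{-j/20}$. Take $j>60L$ and sum over the at most $n^{3L}$ labellings of $Q$.
\end{proof}

\begin{lemma}\label{lem:trace}
Suppose that $Y$ contains a ring, and that $Q$ is $I_u\cup I_v$ or $I_u\cup I_w$. Regard $W=\av{\xi_Y}_Q$ as a kernel on $\Sigma_1^L\times\Sigma_1^L$. Then a.a.s.\ $\|W\|_{2\to2}\le n^{-L/8}$.
\end{lemma}

\begin{proof}
By \eqref{eq:strips} the two cases are alike, so let $Q=I_u\cup I_v$. The trace of $(WW^*)^j$ is the average of $\prod_i\xi_Y(\omega_i)$ over $2j$ labellings which agree on $I_u$ according to a pairing $P_u$, agree on $I_v$ according to a pairing $P_v$, and are otherwise independent. Both pairings have rank $j$, and their join $P_u\vee P_v$ has a single block.

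Fix a family $(P_t)_{t\in Y}$ without singletons, and let $P_t$ be the partition $0$ into singletons for $t\notin Y$. Place the partitions $P_u$, $P_v$ and $0$ on the outer sides of the edges of $I_u$, $I_v$ and $I_w$ respectively. Each edge $e$ now has a partition on either side, say $P$ and $P'$. The probability that its labels are constant on the blocks of both is $n^{-r(P\vee P')}$, except on $Q$, where it is $n^{j-r(P\vee P')}$. Set
\[
\dist_e=\dist(P,P')=2r(P\vee P')-r(P)-r(P').
\]
Since rank is monotone and submodular, $\dist$ satisfies the triangle inequality. Each triangle has three sides and $|Q|=2L$, so
\[
\sum_er(P\vee P')=\tfrac12\sum_e\dist_e+\tfrac32\sum_tr(P_t)+jL.
\]
By \eqref{eq:moment}, the family contributes at most $Cn^\alpha$ to the expected trace, where
\[
\alpha=\eta\sum_tr(P_t)-\tfrac12\sum_e\dist_e+jL.
\]

We bound $\sum_e\dist_e$ from below using the strips of slope $60^\circ$, which cross disjoint sets of edges. Each of the $L$ strips from $I_u$ to $I_v$ contributes at least $\dist(P_u,P_v)=2j-2$. Each of the $L/2$ strips from $I_w$ to itself passes through a triangle $t\in Y$, because $Y$ contains a ring. It therefore contributes at least $2\dist(0,P_t)\ge2j$. Finally $\eta\sum_tr(P_t)\le48\eta L^2j\le0.24jL$, and so $\alpha\le L-0.26jL$.

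With $j=200$ we get $\bE\|W\|_{2\to2}^{2j}\le Cn^{-0.255jL}$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Proofs of the fixed point statements}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
The set $\Omega=\Sigma_1^L$, with formal inversion of words, is a frame for $\Gamma$, since it generates the image of the words of even length in $\Sigma_1$. By Lemma~\ref{lem:pointwise} with $Q=I_u$, a.a.s.\ $\av{T}_{I_u}=1+o(1)$ uniformly in $u$. Given $u$, choose a labelling extending it with probability proportional to $T$, and put $z=\bar w$. Then $uv=z$ in $\Gamma$.

The operator $A$ of Proposition~\ref{prop:criterion} has kernel $W(u,v)/\av{T}_{I_u}$, where $W=\av{T}_{I_u\cup I_v}$. Expand $T$ and write $W=1+W_1+W_2$, where $W_2$ collects the sets $Y$ that contain a ring and $W_1$ the other non-empty sets. By Lemmas~\ref{lem:pointwise} and \ref{lem:trace}, a.a.s.
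\[
\sup|W_1|=o(1)\qquad\text{and}\qquad\|W_2\|_{2\to2}\le n^{-L/9}.
\]
The kernel $W$ is non-negative with row averages $1+o(1)$. Hence $W_2=W-1-W_1$ satisfies $\|W_2\|_{\infty\to\infty}\le3$, and the Riesz--Thorin theorem gives $\|W_2\|_{p\to p}\le3n^{-2L/(9p)}$. The constant kernel kills functions of mean zero. So on these functions $A$ has norm at most $3n^{-2L/(9p)}+o(1)$, uniformly in $p$. The same argument with $I_u\cup I_w$ gives the same bound for $B$.

Proposition~\ref{prop:criterion} thus applies whenever $n^{2L/(9p)}\ge8\Lambda$. By \eqref{eq:L} and $\log8\Lambda\le3\log2\Lambda$, this covers the stated range.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We work in $\Gamma(m,\rho)$ with $\rho\asymp m^{3d-3}$. If $1-2d>1/800$, Theorem~\ref{thm:binomial} suffices. Otherwise let $\eta=2(1-2d)$. Choose disjoint sets $S_1,S_2,S_3$ of $\lfloor m/3\rfloor$ generators each, and let $\Sigma_i=S_i\cup S_i^{-1}$. All words in $\Sigma_1\Sigma_2\Sigma_3$ are cyclically reduced, and $\rho\ge n^{-3/2-\eta}$ for large $m$. With probability at least $1-m(1-\rho)^{\lfloor m/3\rfloor^2}=1-o(1)$, every generator $s\notin S_1$ occurs in a relator $ss's''$ with $s',s''\in S_1$. Then $\Sigma_1$ generates $\Gamma$, and Proposition~\ref{prop:large} applies.
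\end{proof}

\section{From isoperimetry to conformal dimension}\label{sec:upper}

In this section $\Gamma=\langle S\mid R\rangle$ is a fixed presentation by cyclically reduced relators of length three. For a van Kampen diagram $\Delta$, write $|\Delta|$ for its number of faces and $|\partial\Delta|$ for its boundary length. We assume that, for some $0<\beta<1/2$,
\begin{equation}\label{eq:iso}
|\partial\Delta|\ge(1-2\beta)|\Delta|\quad\text{for every reduced diagram }\Delta.
\end{equation}
In particular $\Gamma$ is hyperbolic. Put $j=\lfloor1/(4\beta)\rfloor$, and let
\begin{equation}\label{eq:kappa}
\kappa=\frac{2-\beta}{1+\beta}\qquad\text{or, when $\beta\le\tfrac1{16}$,}\qquad\kappa=2-(2/3)^j.
\end{equation}
Everything below holds for either choice.

\begin{proposition}\label{prop:upper}
Suppose that $\Gamma$ is non-elementary, that \eqref{eq:iso} holds, and that the link is connected with all degrees at most $N$. Then
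\[
\Confdim(\bdry\Gamma)\le\frac{\log2N}{\log\kappa}.
\]
\end{proposition}

\subsection{Growth in diagrams}

Let $Y$ be a set of faces of a reduced diagram $\Delta$, and define $\partial Y$ as in Section~\ref{sec:large}. Fill in the holes of the union of the closed faces of $Y$. The components of the result are reduced diagrams whose boundary edges lie in $\partial Y$. So
\begin{equation}\label{eq:cheeger}
|\partial Y|\ge(1-2\beta)|Y|.
\end{equation}
The \emph{dual graph} of $\Delta$ has a vertex for each face and an edge for each interior edge. If $Y$ spans a connected subgraph with first Betti number $c(Y)$, then
\begin{equation}\label{eq:euler}
|\partial Y|=|Y|+2-2c(Y).
\end{equation}
Hence $c(Y)\le1+\beta|Y|$.

Fix a face of $\Delta$, and let $Y_i$ be the ball of radius $i$ about it in the dual graph. Write $b_i=|Y_i|$ and $c_i=c(Y_i)$. The set $\partial Y_i$ consists of $\ell_i$ boundary edges of $\Delta$ and of $f_i$ edges which separate $Y_i$ from $Y_{i+1}\setminus Y_i$.

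\begin{lemma}\label{lem:growth}
For every $i_0\ge j$ we have $\sum_{i\ge i_0}\kappa^{-i}(\ell_i+2)\ge\frac12\kappa^{-i_0}b_{i_0}$.
\end{lemma}

\begin{proof}
Counting vertices and edges gives $c_{i+1}\ge c_i+f_i-(b_{i+1}-b_i)$. By \eqref{eq:euler}, $f_i=b_i+2-2c_i-\ell_i$. Therefore
\begin{equation}\label{eq:recursion}
b_{i+1}\ge2b_i+2-c_i-c_{i+1}-\ell_i.
\end{equation}
For the first choice of $\kappa$, the bound $c_i\le1+\beta b_i$ turns this into $b_{i+1}\ge\kappa b_i-\ell_i$. Multiply by $\kappa^{-i-1}$ and sum over $i\ge i_0$. As $(b_i)$ is bounded, the claim follows.

For the second choice, let $i\ge j$ and take a breadth-first spanning tree of $Y_i$. It omits $c_i$ edges. Add to $Y_{i-j}$ the paths in the tree that lead to the ends of these edges. We get a connected set of at most $b_{i-j}+2jc_i$ faces, with Betti number at least $c_i$. So $c_i\le1+\beta(b_{i-j}+2jc_i)$, and since $2\beta j\le1/2$ we obtain $c_i\le2+2\beta b_{i-j}$. Now \eqref{eq:recursion} gives
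\[
\ell_i+2\ge2b_i-b_{i+1}-4\beta b_{i+1-j}.
\]
Multiply by $\kappa^{-i-1}$ and sum over $i\ge i_0$, using $b_i\le b_{i_0}$ for $i<i_0$. This yields
\[
\sum_{i\ge i_0}\frac{\ell_i+2}{\kappa^{i+1}}\ge\Big(\frac2\kappa-1-4\beta\kappa^{-j}\Big)\sum_{i\ge i_0}\frac{b_i}{\kappa^i}+\Big(1-\frac{4\beta}{\kappa-1}\Big)\frac{b_{i_0}}{\kappa^{i_0}}.
\]
Here $\kappa\ge3/2$, $\beta\le1/16$ and $2/\kappa-1\ge\frac12(2/3)^j$. So the first bracket is non-negative and the second is at least $1/2$.
\end{proof}

\subsection{A visual metric}

Let $X$ be the Cayley complex. The \emph{gallery graph} $G$ has the edges of $X$ as its vertices, two of them being adjacent when they lie in a common triangle. We denote its metric by $d_G$. Under the hypotheses of Proposition~\ref{prop:upper}, $G$ is connected with degrees at most $2N$, and $\Gamma$ acts on it properly and cocompactly. So $G$ is hyperbolic, and the map sending an edge to one of its endpoints is a quasi-isometry to $X^{(1)}$. The constants in the rest of this section may depend on the presentation.

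\begin{lemma}\label{lem:detour}
There is $c_*>0$ with the following property. If $z$ is an edge of a geodesic $\sigma$ in $X^{(1)}$, and $\gamma$ is an edge path with the same endpoints as $\sigma$, then
\[
\sum_{e\in\gamma}\kappa^{-d_G(z,e)}\ge c_*.
\]
\end{lemma}

\begin{proof}
Let $i_0\ge j$ be a large constant, chosen below. We may assume that $d_G(z,e)>i_0+1$ for all $e\in\gamma$. Take a reduced diagram $\Delta$ with boundary $\sigma\gamma^{-1}$. The boundary path traverses $z$ only once, so $z$ lies on a face of $\Delta$. Let $Y_i$ be the balls about this face.

The edges of the faces of $Y_i$ map to within $d_G$--distance $i+1$ of $z$. Write $\ell_i=s_i+g_i$, where $s_i$ counts edges of $\sigma$ and $g_i$ edges of $\gamma$. Then
\[
s_i\le2i+3,\qquad g_i\le\#\{e\in\gamma:d_G(z,e)\le i+1\},
\]
the first because $\sigma$ is a geodesic.

Consider the distance in $X^{(1)}$ from the start of $\sigma$. Its increments along the oriented boundary of $Y_i$ add up to zero. They all have modulus at most $1$, and those along $\sigma$ are all $+1$ or all $-1$. Hence $s_i\le f_i+g_i$. For $i\le i_0$ we have $g_i=0$, so by \eqref{eq:cheeger}
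\[
(1-2\beta)b_i\le2f_i\le6(b_{i+1}-b_i).
\]
Thus $b_{i_0}\ge(1+\frac{1-2\beta}{6})^{i_0}$. On the other hand, $\sum_{i\ge i_0}\kappa^{-i}(s_i+2)\le C(i_0+1)\kappa^{-i_0}$. If $i_0$ is large enough in terms of $\beta$, Lemma~\ref{lem:growth} therefore gives
\[
\kappa^{-i_0}\le\sum_i\kappa^{-i}g_i\le\frac{\kappa^2}{\kappa-1}\sum_{e\in\gamma}\kappa^{-d_G(z,e)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix a vertex $o$ of $G$, and write $(e|e')$ for the Gromov product based at $o$. Following Floyd \cite{Flo}, let $\vartheta(e,e')$ be the infimum of $\sum_{i=0}^r\kappa^{-d_G(o,e_i)}$ over all paths $e=e_0,\dots,e_r=e'$ in $G$. This function satisfies the triangle inequality. Summing along a geodesic shows that $\vartheta(e,e')\le C\kappa^{-(e|e')}$.

We claim that the reverse inequality also holds, up to a constant. This is clear when $d_G(e,e')$ is bounded, so suppose that it is large. Consecutive edges $e_i$ share a vertex of $X$. So some of them form an edge path $\gamma$ from an endpoint of $e$ to an endpoint of $e'$. Let $\sigma$ be a geodesic of $X^{(1)}$ with the same ends. By the stability of quasi-geodesics, $\sigma$ has an edge $z$ with $d_G(o,z)\le(e|e')+C$. Lemma~\ref{lem:detour} now gives
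\[
\sum_i\kappa^{-d_G(o,e_i)}\ge\kappa^{-d_G(o,z)}\sum_{e''\in\gamma}\kappa^{-d_G(z,e'')}\ge c_*\kappa^{-C}\kappa^{-(e|e')}.
\]

It follows that $\vartheta$ extends, by taking limits, to a metric on $\bdry G$ comparable to $\kappa^{-(\cdot|\cdot)}$. This is a visual metric, so it belongs to the conformal gauge of $\bdry\Gamma$. By Coornaert's theorem \cite{Coo} it is Ahlfors regular of dimension $h/\log\kappa$, where $h=\limsup\frac1r\log|B_G(o,r)|$. Finally $h\le\log2N$.
\end{proof}

\section{Conformal dimension of random triangular groups}\label{sec:confdim}

Let $\log m\le D\le m^{1/2}$. The number of relators containing a given generator is binomial with mean at most $24D$. By Chernoff's inequality, a.a.s.\ all degrees in the link are at most $N=600D$. The link is connected by Theorem~\ref{thm:link}. At the densities considered below the group is a.a.s.\ infinite and has property (T), so it is non-elementary. To apply Proposition~\ref{prop:upper}, it remains to find $\beta$.

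\begin{proof}[Proof of Theorem~\ref{thm:confdim}]
The lower bounds follow from Theorems~\ref{thm:binomial} and \ref{thm:density}, and the middle inequality is \eqref{eq:bourdon}.

By \cite[Lemma 7]{ALS}, if $\rho=m^{3(d-1)+o(1)}$ with $d<1/2$ and $\eps'>0$, then a.a.s.\ all reduced diagrams satisfy $|\partial\Delta|\ge3(1-2d-\eps')|\Delta|$. So \eqref{eq:iso} holds for any fixed $\beta>3d-1$. As $\beta\to3d-1$, the first value of $\kappa$ in \eqref{eq:kappa} tends to $(1-d)/d$, and Proposition~\ref{prop:upper} gives the upper bound. The second value satisfies
\begin{equation}\label{eq:logkappa}
1/\log_2\kappa\le1+2(2/3)^{\lfloor1/(4\beta)\rfloor},
\end{equation}
which gives the last assertion.
\end{proof}

For Theorem~\ref{thm:additive} we need $\beta$ to tend to zero at a definite rate. The first step of the next proof is a quantitative form of the counting argument of Gromov and Ollivier \cite[Chapter V]{Oll}.

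\begin{lemma}\label{lem:iso}
Let $D\ge\log m$, and suppose that $K=\lfloor\log m/(20\log D)\rfloor$ is at least $256$. Then a.a.s.\ $\Gamma\in\Gamma(m,\rho)$ satisfies \eqref{eq:iso} with $\beta=16/K$.
\end{lemma}

\begin{proof}
We first show that a.a.s.\ $|\partial Y|\ge|Y|$ for every set $Y$ of at most $K$ faces in a reduced diagram.

Number the distinct relators on the faces of $Y$ so that their multiplicities satisfy $m_1\ge m_2\ge\cdots$. Each side of a face has a \emph{type}, made of the number of its relator and its position in that relator. The \emph{pattern} of $Y$ records the types, which pairs of sides are glued, and whether the two letters of a glued pair are equal or inverse. Since $K\le\log m\le D$, there are at most $(CD)^{4K}$ patterns.

As the diagram is reduced, glued sides have different types. Charge each glued pair to the lexicographically larger type, and let $a_i$ be the number of positions in relator $i$ that are charged. There are at most $\sum m_ia_i$ glued pairs. If $|\partial Y|<|Y|$, there are more than $|Y|=\sum m_i$ of them, so $\sum m_i(1-a_i)<0$. By Abel summation, $\sum_{i\le r}(1-a_i)\le-1$ for some $r$. A letter in a charged position is determined by an earlier letter. So the probability that $R$ contains $r$ distinct relators which fit the pattern is at most
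\[
\prod_{i\le r}\rho\,(2m)^{3-a_i}\le\frac{(4D)^K}{2m}.
\]
Summing over the patterns, the probability of failure is at most $D^{10K}/m\le m^{-1/2}$ for large $m$.

By \eqref{eq:euler}, every connected subgraph of a dual graph with at most $K$ vertices now has Betti number at most $1$. Let $Y$ be a component of the dual graph of a reduced diagram. It is a plane graph with $c(Y)$ bounded regions and at most $3|Y|/2$ edges. The outer boundaries of these regions are distinct cycles, and each edge lies on at most two of them. So at most $12|Y|/K$ of these cycles are longer than $K/4$.

Any two of the other cycles are at distance more than $K/2$. If there are at least two of them, choose a vertex on each. The balls of radius $K/4$ about these vertices are disjoint, and each has at least $K/4$ vertices. So there are at most $1+4|Y|/K$ such cycles. Altogether $c(Y)\le1+16|Y|/K$, that is, $|\partial Y|\ge(1-32/K)|Y|$. Summing over the components proves the lemma.
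\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
The lower bound is Theorem~\ref{thm:binomial}. If $c$ is small, then $K\ge256$ and Lemma~\ref{lem:iso} gives \eqref{eq:iso} with $\beta=16/K\le1/16$. By Proposition~\ref{prop:upper} and \eqref{eq:logkappa},
\[
\Confdim(\bdry\Gamma)\le\big(1+2(2/3)^{\lfloor K/64\rfloor}\big)\log_2(1200D).
\]
After decreasing $c$, we have $2(2/3)^{\lfloor K/64\rfloor}\le m^{-c/\log D}$ for $D\le m^c$. When $D\le m^{c/\log\log m}$, this is at most $1/\log m$.
\end{proof}

\section{Fixed points in the Gromov density model}\label{sec:gromov}

We may assume that each cyclically reduced word of length $l$ is a relator independently with probability $\rho\asymp(2k-1)^{-(1-d)l}$. Let $a,b$ be two of the generators of the free group $F_k$. For letters $x,y$, let $\Sigma(J;x,y)$ be the set of reduced words of length $J$ that begin with $x$ and end with $y$. It has $(2k-1)^{J+O(1)}$ elements.

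\begin{lemma}\label{lem:generate}
For $J\ge10$, the subgroup of $F_k$ generated by $\Sigma(J;a,y)$ contains all words of even length.
\end{lemma}

\begin{proof}
Let $H=a^{-1}\langle\Sigma(J;a,y)\rangle a$. Let $g,g'$ be reduced words of the same length, $1$ or $2$, which do not begin with $a^{-1}$. Then $ag$ and $ag'$ can be completed by a common suffix to words of $\Sigma(J;a,y)$, so $Hg=Hg'$.

Given a letter $x$, choose a letter $t\ne a^{-1},x^{-1}$. Then $Hbx=Htx$, and this coset does not depend on $x$. Taking $x=b^{-1}$ shows that it is $H$. So $Hbx=H$, and $Hx=Hb$, for every letter $x$. Hence $H$ contains the normal subgroup of words of even length.
\end{proof}

Theorem~\ref{thm:gromov} follows by combining the two cases below: the first when $1-2d\le1/800$, and the second otherwise.

\subsection{Densities close to $1/2$}

Suppose that $\eta=2(1-2d)\le1/400$. Write $l=l_1+l_2+l_3$ with $l_1\le l_2\le l_3\le l_1+1$, and let $\Sigma_1=\Sigma(l_1;a,a^{-1})$ and $n=|\Sigma_1|$. The sets $\Sigma(l_2;a^{-1},a)$ and $\Sigma(l_3;b,b^{-1})$ have at least $n$ elements, as one sees by permuting letters and repeating an interior letter. Choose in them subsets $\Sigma_2$ and $\Sigma_3$ of size $n$ that are closed under inversion.

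Distinct triples in $\Sigma_1\times\Sigma_2\times\Sigma_3$ give distinct cyclically reduced words of length $l$. Moreover $\rho=n^{-3(1-d)+o(1)}\ge n^{-3/2-\eta}$. By Lemma~\ref{lem:generate} and Proposition~\ref{prop:large}, a.a.s.\ $\Gamma$ has $F(p,\Lambda)$ for
\[
2\le p\le\frac{l\log(2k-1)}{40000\,(1-2d)\log2\Lambda}.
\]

\subsection{All densities above $1/4$}

We show that a.a.s.\ $\Gamma$ has $F(p,\Lambda)$ for
\begin{equation}\label{eq:quarter}
2\le p\le\frac{(4d-1)\,l\log(2k-1)}{80\log2\Lambda}.
\end{equation}

Let $K=2s+1$ be the least odd integer with $(4d-1)K\ge8$, so that $K\le10/(4d-1)$. Let $J$ be the largest odd integer with $KJ\le l-2$, and let $r=l-KJ-1\ge1$. Put
\[
\Omega_+=\Sigma(J;a,a),\qquad\Omega=\Omega_+\cup\Omega_+^{-1},\qquad n=|\Omega_+|=(2k-1)^{l/K+O(1)}.
\]
As $J$ is odd, Lemma~\ref{lem:generate} shows that $\Omega$ is a frame with $\Gamma_0=\Gamma$.

Consider tuples made of $u\in\Omega$, of $u_1,\dots,u_s\in\Omega_+$ and of $z_1,\dots,z_s\in\Omega_+^{-1}$. Write $U=u_1\cdots u_s$ and $Z=z_1\cdots z_s$. Distinct tuples give distinct cyclically reduced words $ubUZ^{-1}b^r$ of length $l$. The expected number of these that are relators is $n^{dK+o(1)}$. Let $T$ be $\rho^{-1}$ times the indicator function of the tuples that give relators. We write $\av{\cdot}$ for the average over tuples, with subscripts showing the variables that are held fixed.

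For $1\le i\le s$, let $h=\lfloor(i-1)/2\rfloor$, and split $(u,u_1,\dots,u_i)$ into
\[
\alpha=(u,u_1,\dots,u_h)\qquad\text{and}\qquad\alpha'=(u_{h+1},\dots,u_i).
\]
Define the kernel $W_i(\alpha,\alpha')=\av{T}_{\alpha,\alpha'}$.

\begin{lemma}\label{lem:blocks}
A.a.s.\ the row averages of all the $W_i$ are uniformly $1+o(1)$, and for all $p\ge2$
\[
\|W_i-1\|_{p\to p}\le3n^{-(1+(s-i)/2)/p}.
\]
\end{lemma}

\begin{proof}
Let $N$ be the matrix which counts the relators with given $(\alpha,\alpha')$. Let $D_1$ and $D_2$ be its expected row and column sums. Each of $\alpha,\alpha'$ has at most $(i+2)/2$ blocks, and
\[
dK-\frac{i+2}{2}=\Big(d-\frac14\Big)K-\frac34+\frac{s-i}{2}\ge\frac54+\frac{s-i}{2}.
\]
So $D_1,D_2\ge n^{5/4+(s-i)/2-o(1)}$. Chernoff's inequality gives the claim on row averages, and hence $\|W_i-1\|_{\infty\to\infty}\le3$.

The matrix $N-\bE N$ is a sum of independent centred matrices, one for each tuple, each having a single non-zero entry of modulus at most $1$. Its variance parameter is at most $\max(D_1,D_2)$. By the matrix Bernstein inequality \cite[Theorem 1.6]{Tro}, a.a.s.\ its spectral norm is $O\big((\max(D_1,D_2)\log n)^{1/2}\big)$. Therefore
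\[
\|W_i-1\|_{2\to2}=\frac{\|N-\bE N\|}{(D_1D_2)^{1/2}}\le n^{-(1+(s-i)/2)/2}.
\]
The Riesz--Thorin theorem completes the proof.
\end{proof}

The lemma holds equally for the kernels formed with the $z_i$ in place of the $u_i$. It implies that $w(u)=\av{T}_u$ is uniformly $1+o(1)$.

Let $p$ satisfy \eqref{eq:quarter}, so that $n^{1/p}\ge100\Lambda$ for large $l$. Suppose that $\Gamma$ fails $F(p,\Lambda)$, and take the action given by Lemma~\ref{lem:rescale}. For $x\in E$ set
\[
y=\av{U\cdot x},\quad y(u)=\frac{\av{T\,(U\cdot x)}_u}{w(u)},\qquad y'=\av{Z\cdot x},\quad y'(u)=\frac{\av{T\,(Z\cdot x)}_u}{w(u)}.
\]
Each relator gives $ubU=b^{-r}Z$ in $\Gamma$. Since the action is affine,
\begin{equation}\label{eq:relation}
ub\cdot y(u)=b^{-r}\cdot y'(u)\qquad\text{for all }u\in\Omega.
\end{equation}

We have $y(u)-y=\av{(T/w(u)-1)(U\cdot x-x)}_u$, and
\[
U\cdot x-x=\sum_{i=1}^s\pi(u_1\cdots u_h)f_i(\alpha'),\qquad f_i(\alpha')=\pi(u_{h+1}\cdots u_{i-1})(u_i\cdot x-x),
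\]
where $h$ and $\alpha'$ depend on $i$ as above. Here $\|f_i\|_p=\cE(x)$, because an element and its inverse move $x$ by the same distance. So the $i$-th term of $y(u)-y$ is obtained in three steps: apply the kernel $W_i/w(u)-1$ to $f_i$, apply the isometries $\pi(u_1\cdots u_h)$, and average over $u_1,\dots,u_h$. The last two steps do not increase the $L^p$--norm. By \eqref{eq:vector} and Lemma~\ref{lem:blocks},
\[
\|y(\cdot)-y\|_p\le\Lambda\Big(o(1)+3\sum_{i=1}^s(100\Lambda)^{-1-(s-i)/2}\Big)\cE(x)\le\frac{\cE(x)}{20}.
\]
The same bound holds for $y'(\cdot)-y'$.

Put $x_1=b\cdot y$ and $x_2=b^{-r}\cdot y'$. By \eqref{eq:relation}, the function $u\mapsto u\cdot x_1-x_2$ has $L^p$--norm at most $\cE(x)/10$. As $\Omega$ is closed under inversion, so does $u\mapsto u\cdot x_2-x_1$. Averaging these two functions gives
\[
\cE\Big(\frac{x_1+x_2}{2}\Big)\le\frac{\cE(x)}{10}.
\]
Since $x$ was arbitrary, this contradicts $\inf\cE>0$. This proves \eqref{eq:quarter}, and with it Theorem~\ref{thm:gromov}.\qed

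\end{document}
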